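\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\IE}{{\mathbb E}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\1}[1]{{\mathbf 1}_{\{#1\}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\capa}{\operatorname{Cap}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lmm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{df}[theo]{Definition}
\newtheorem{example}[theo]{Example}

\title{On Gaussian estimates, hitting probabilities and intersections
of many-dimensional martingales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
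We study uniformly elliptic martingales in $\R^d$ with bounded jumps, with no
Markov, stationarity or continuity assumption. Gaussian heat kernel estimates
are known to fail for such processes by powers of the time. We prove that the
failure is confined to few times and few sites. The Gaussian upper bound holds,
conditionally on any earlier moment, once an arbitrarily small proportion of
times is discarded in an adapted way, and a matching lower bound holds at most
space-time points. After an arbitrarily small proportion of sites is removed
from a box, every subset of what remains is hit with probability comparable to
its normalized classical capacity. We also extend the theorems of P\'olya and
Erd\H os--Taylor: two independent planar martingales meet infinitely often, even
if both are transient, and in dimensions up to four their ranges have infinite
intersection.
\\[.3cm]\textbf{Keywords:} controlled random walk, heat kernel, capacity,
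collisions, range
\\[.3cm]\textbf{AMS subject classifications:} 60G42, 60J45, 60G17
\end{abstract}

\section{Introduction and results}
\label{s_intro}

Let $X=(X_n,n\geq 0)$ be a martingale in~$\R^d$ whose jumps are bounded and
whose conditional covariances are uniformly nondegenerate. The law of the next
jump may depend on the whole past in any way, so one can imagine that an
adversary chooses it. For $d\geq2$, such a process visits at least
$n^{\frac12+\delta}$ sites by time~$n$ with very high probability~\cite{MPRV}.
Menshikov and Popov~\cite{MP} extended this to a class of submartingales, and
asked whether the range of a martingale can be of smaller order than that of
simple random walk. Since the range counts the single points that are hit,
their problem is the first case of two broader ones:
\begin{itemize}
\item Does $X$ hit a given set about as easily as simple random walk does?
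\item Do independent martingales meet, and do their ranges intersect, in the
dimensions where simple random walks do?
\end{itemize}

For simple random walk, and for diffusions in divergence form~\cite{Ar}, such
questions are settled by Gaussian estimates of the transition probabilities.
For martingales these estimates are false. Gurel-Gurevich, Peres and
Zeitouni~\cite{GPZ} showed that on the line $\IP[|X_n|\leq1]$ can decay as an
arbitrarily small power of~$n$; see also~\cite{Al,LPSm}. Armstrong and
Zeitouni~\cite{AZ} identified the worst exponent in every dimension, and it is
smaller than~$d/2$.

The positive results we know of are of two kinds. The estimates of
Krylov~\cite{Kr} and Krylov--Safonov~\cite{KS} (see~\cite{HZ} for a recent
kinetic version) need no Markov property, but they measure a set by a power of
its volume and do not give the Brownian order for thin sets. For Markov
processes, Escauriaza~\cite{Es} and Mustapha~\cite{Mu} proved Gaussian
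estimates with a weight built from a solution of the adjoint equation, and
Bauman~\cite{Ba} proved a Wiener test with a capacity that depends on the
operator. These are the closest predecessors of our results. Their proofs rest
on the Harnack inequality for the generator, and in our setting there is no
generator. Collisions~\cite{BPS,HH,KP,PRU} and intersections~\cite{ET,LPS} have
likewise been studied for Markov chains.

We turn to precise statements. The symbol $\|\cdot\|$ stands for the Euclidean
norm of a vector and the operator norm of a matrix. Fix $d\geq1$, $K\geq1$ and
$\lambda\in(0,1]$. For a process $X$ adapted to $(\F_n,n\geq0)$, put
\[
 \xi_j=X_{j+1}-X_j,\qquad a_j=\IE(\xi_j\xi_j^{T}\mid\F_j),\qquad
 \RR_n=\{X_0,\ldots,X_n\}.
\]

\begin{df}
\label{d_terms}
The process $X$ is called
\begin{itemize}
\item[(a)] an elliptic martingale, if $\IE(\xi_j\mid\F_j)=0$,
$\|\xi_j\|\leq K$ and $a_j\geq\lambda I$ a.s.\ for all~$j$;
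\item[(b)] irreducible, if it lives on $\Z^d$ and there is $h>0$ such that
$\IP[\xi_j=e\mid\F_j]\geq h$ a.s.\ for all $j$ and all unit vectors $e\in\Z^d$.
\end{itemize}
\end{df}
Up to the values of the constants, (a) describes the class of martingales
considered in~\cite{MP}. Unless we say otherwise, $c,C,c_0,C_0,\ldots$ are
positive constants that depend only on $d,K,\lambda$, and those without a
subscript may change from line to line.

\begin{example}
\label{ex_radial}
In the plane, let each jump be the sum of a radial step $\pm1$ and a tangential
step $\pm\sqrt u$, with independent fair signs. Then $\|X\|$ behaves like a
Bessel process of dimension $1+u$, and $X$ is transient when $u>1$
(cf.~\cite{GMMW}). In the opposite direction, for every $p<\frac12$ there is an
elliptic martingale on~$\Z^2$ that typically makes at least $n^{p}$ visits to
the origin by time~$n$ \cite[Example~4.1]{MP}. So no comparison with simple
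random walk, in either direction, can hold at all times and all sites.
\end{example}

Our main result is that the Gaussian upper bound is restored by an adapted
weight which is of order one at most times. For a small enough $c_0$, write
\[
 p_m(x)=(m+1)^{-d/2}\exp\Big(-\frac{c_0\|x\|^2}{m+1}\Big),\qquad m\geq0.
\]

\begin{theo}
\label{t_upper}
There is $\alpha=\alpha(d,K,\lambda)>0$ such that every elliptic martingale
admits an adapted process $W_t\in(0,1]$, $t\geq1$, with the following
properties. For all $t\geq1$, $0\leq s\leq t$ and $y\in\R^d$,
\begin{equation}
\label{eq_upper}
 \IE\big(W_t\1{\|X_t-y\|\leq1}\mid\F_s\big)\leq p_{t-s}(y-X_s),
\end{equation}
and for all $n\geq1$,
\begin{equation}
\label{eq_weight}
 \sum_{t=1}^n\IE(W_t^{-\alpha}\mid\F_0)\leq Cn.
\end{equation}
\end{theo}
Thus, if we discard the times at which $W_t<\vartheta$, whose expected
proportion is at most $C\vartheta^\alpha$, the Gaussian bound holds with
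constant~$1/\vartheta$. The same weight serves for all $s$ and~$y$, so
\eqref{eq_upper} can be iterated to give bounds for any number of times.

In what follows $R$ is always a power of~$2$, and
$\Lambda_R=\Z^d\cap[-R,R)^d$. The next theorem shows that \eqref{eq_upper} has
the right order at most points.

\begin{theo}
\label{t_lower}
There is $r_0=r_0(d,K,\lambda)$ such that for every $\eps>0$ one can find
$\delta,R_0>0$, depending only on $\eps,d,K,\lambda$, with the following
property. If $R\geq R_0$ and $X$ is an elliptic martingale with
$X_0\in[-R,R]^d$, then
\begin{equation}
\label{eq_lower}
 \IE\big(W_t\1{\|X_t-y\|\leq r_0}\big)\geq\delta R^{-d}
\end{equation}
for all but at most $\eps R^{d+2}$ pairs $(t,y)$ with $R^2\leq t<2R^2$ and
$y\in\Lambda_R$.
\end{theo}

For $d\geq2$ and nonempty $A\subset\Lambda_R$, define
\[
 G(x)=\begin{cases}(1+\|x\|)^{2-d},&d\geq3,\\[2pt]
 \ln\big(2+\frac{R}{1+\|x\|}\big),&d=2,\end{cases}
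 \qquad
 \frac1{\capa(A)}=\min_\nu\sum_{x,y}G(x-y)\nu(x)\nu(y),
\]
where $\nu$ runs over the probability measures on~$A$. Simple random walk
started at distance of order~$R$ from~$A$ hits it in time of order~$R^2$ with
probability of order $R^{2-d}\capa(A)$; see e.g.~\cite{BPP}. Off a small set of
sites, every elliptic martingale does the same.

\begin{theo}
\label{t_cap}
Let $d\geq2$ and $\eps>0$. There are $C_\eps,R_0$, depending only on
$\eps,d,K,\lambda$, such that the following holds. For every $R\geq R_0$ and
every elliptic martingale with $X_0\in[-R,R]^d$ there is a deterministic set
$\Lambda'\subset\Lambda_R$ with $|\Lambda_R\setminus\Lambda'|\leq\eps R^d$ such
that, for \emph{all} nonempty $A\subset\Lambda'$,
\begin{equation}
\label{eq_cap}
 \frac{\capa(A)}{C_\eps R^{d-2}}\leq
 \IP\big[\dist(X_t,A)\leq r_0\text{ for some }t<3R^2\big]
 \leq \frac{C_\eps\capa(A)}{R^{d-2}}.
\end{equation}
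If $X$ is irreducible, $r_0$ can be replaced by~$0$, with constants that also
depend on~$h$.
\end{theo}

The answer to the second question involves no exceptional sets.

\begin{theo}
\label{t_meet}
Let $X^1,\ldots,X^k$, $k\geq2$, be independent elliptic martingales in~$\R^d$,
with arbitrary laws and starting points.
\begin{itemize}
\item[(i)] If $(k-1)d\leq2$, then a.s.\ there are infinitely many $t$ such that
$X^1_t,\ldots,X^k_t$ are all within distance $r_0$ of one point of~$\Z^d$.
\item[(ii)] If $d\geq2$ and $k(d-2)\leq d$, then a.s.\ infinitely many points
of $\Z^d$ are within distance $r_0$ of all $k$ trajectories.
\end{itemize}
For irreducible martingales $r_0$ can be replaced by~$0$ in~(ii). The same is
true in~(i) if, in addition, they stay put with conditional probability at
least~$h$ at each step.
\end{theo}
Part~(i) covers two martingales in the plane and three on the line. For
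instance, two independent copies of the transient process of
Example~\ref{ex_radial} come within bounded distance infinitely often.
Part~(ii) covers any number of martingales for $d=2$, three for $d=3$, and two
for $d=4$. Both conditions are sharp, since they are already necessary for
simple random walks (see~\cite{ET} for~(ii)).

The martingale case of the problem in~\cite{MP} comes out as a by-product. Put
$\varphi_n=\sum_{m=0}^n(m+1)^{-d/2}$, which is of order $\ln n$ for $d=2$ and
bounded for $d\geq3$.

\begin{cor}
\label{c_range}
Let $X$ be an elliptic martingale and $d\geq2$. Then
\[
 \IP\big[|\RR_n|<cm/\varphi_m\big]\leq2^{-\lfloor n/m\rfloor}
 \qquad\text{for }1\leq m\leq n.
\]
If $X$ lives on~$\Z^d$, then $cn/\varphi_n\leq\IE|\RR_n|\leq Cn/\varphi_n$ for
$n\geq1$.
\end{cor}

All these results rest on one construction. For Brownian motion, the density of
the position at time~$t$ given the past up to time~$s$ is a martingale in~$s$,
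and it is Gaussian. For an elliptic martingale we build a substitute which is
an exact supermartingale and, for most~$t$, is comparable to a Gaussian at all
earlier times at once.

\begin{theo}
\label{t_key}
Let $X$ be an elliptic martingale. There are an adapted process $\Xi_t\geq1$
and, for each $t\geq1$ and $y\in\R^d$, a positive supermartingale
$(Z^t_s(y),0\leq s\leq t)$ with $Z^t_0(y)=t^{-d/2}e^{-\|y-X_0\|^2/2t}$, such
that
\begin{align}
 Z^t_s(y)&\leq e^{C_1\Xi_t}\,p_{t-s}(y-X_s)&&\text{for all }y,\label{Z_up}\\
 Z^t_s(y)&\geq e^{-C_1\Xi_t}(t-s+1)^{-d/2}
   &&\text{if }\|y-X_s\|^2\leq t-s+1,\label{Z_low}
\end{align}
and
\begin{equation}
\label{Xi_mom}
 \sum_{t=1}^n\IE(e^{c_1\Xi_t}\mid\F_0)\leq Cn\qquad\text{for all }n\geq1.
\end{equation}
\end{theo}
The idea is that an adversary who wants to distort the law of $X_t$ by a large
factor has to vary the covariance on many scales before time~$t$. But the
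accumulated covariance is a Lipschitz function of time, so by a lemma of
Jones~\cite{Jo} its deviations from linearity are square summable over scales
at most~$t$. We take for $Z$ the likelihood ratio for the drift of a Brownian
bridge to~$y$, a device familiar from the simulation of conditioned
diffusions~\cite{DH}, and replace the unknown future covariance by an average
over the recent past. The errors of this forecast turn out to enter only
through their squares and through martingales. A square Carleson condition
plays a similar part in the perturbation theory of elliptic measure~\cite{FKP}.

Theorem~\ref{t_key} is proved in Section~\ref{s_key}. We deduce
Theorems~\ref{t_upper} and~\ref{t_lower} in Section~\ref{s_gauss},
Theorem~\ref{t_cap} in Section~\ref{s_cap}, and Theorem~\ref{t_meet} and
Corollary~\ref{c_range} in Section~\ref{s_meet}. Section~\ref{s_final} contains
comments and questions. We often use the following fact without mention: if
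$\sigma$ is a finite stopping time, then $X_{\sigma+\cdot}$, conditioned on an
event of $\F_\sigma$, is an elliptic martingale with the same constants.

\section{Supermartingales comparable to the heat kernel}
\label{s_key}

Set $a_j=I$ for $j<0$, so that $\lambda I\leq a_j\leq K^2I$ for all $j\in\Z$.
Fix $t\geq1$; most of the notation below depends on it. For $k\geq0$ let
\[
 I_k=\{j\in\Z:2^k\leq t-j<2^{k+1}\},\qquad
 \bar a_k=2^{-k-1}\sum_{j\in I_{k+1}}a_j .
\]
The block $I_{k+1}$ precedes $I_k$, and $\bar a_k$ is our forecast of the
covariance during~$I_k$. With $k_t=\lfloor\log_2t\rfloor$, the errors are
measured by
\[
 \omega_k=2^{-k}\max_{I'\subset I_k}\Big\|\sum_{j\in I'}(a_j-\bar a_k)\Big\|,
 \qquad S_t=\sum_{k=0}^{k_t}\omega_k^2,
\]
the maximum being over intervals~$I'$. Note that $S_t$ is $\F_t$-measurable.
The first lemma holds for every realization of $(a_j)$.

\begin{lmm}
\label{l_jones}
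We have $\sum_{t=1}^ne^{cS_t}\leq Cn$ for all $n\geq1$.
\end{lmm}
\textit{Proof.}
For a function $V$ on $\R$ and a dyadic interval~$J$, let
\[
 \beta(J)=|J|^{-1}\inf_{\ell\text{ affine}}\ \sup_{3J}\|V-\ell\|,
\]
where $3J$ is concentric with $J$ and three times as long. Jones' lemma
(\cite{Jo}, see also~\cite{Do}) states that if $V$ is real-valued and
$1$-Lipschitz, then
\begin{equation}
\label{carleson}
 \sum_{J\subset J_0}\beta(J)^2|J|\leq C|J_0|
 \qquad\text{for every dyadic interval }J_0.
\end{equation}
Applying this to each entry, we get \eqref{carleson} for a piecewise linear
matrix function $V$ with $V(j+1)-V(j)=a_j$.

Let $J$ be the dyadic interval of length $2^{k+2}$ containing~$t$, and let $L$
be the slope of a best approximation on $3J\supset[t-2^{k+2},t]$. The sum of
$a_j-L$ over any subinterval of $I_k\cup I_{k+1}$ has norm at most
$2|J|\beta(J)$. Hence $\omega_k\leq C\beta(J)$.

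Take $J_0=[0,2^N)$ with $4n\leq2^N<8n$ and put
$f=\sum_{J\subset J_0}\beta(J)^2\mathbf 1_J$. For $t\leq n$ we have
$S_t\leq Cf$ on $[t,t+1)$. Using \eqref{carleson} $i$ times,
\[
 \int f^i\leq i!\sum_{J_0\supset J_1\supset\cdots\supset J_i}
 \beta(J_1)^2\cdots\beta(J_i)^2|J_i|\leq i!\,C^i|J_0|.
\]
Summing the exponential series gives the lemma.
\qed

For $0\leq j<t$ with $j\in I_k$, define the symmetric matrices
\[
 \Gamma_j=\frac{\bar a_k^{-1}}{t-j},\qquad
 P_0=\frac It,\qquad P_{j+1}=P_j+\Gamma_ja_j\Gamma_j,\qquad
 A_j=\Gamma_j-P_{j+1}.
\]
The matrices $\Gamma_j$, $P_{j+1}$ and $A_j$ are $\F_j$-measurable. The
eigenvalues of $\Gamma_ja_j\Gamma_j$ are comparable to $(t-j)^{-2}$, so
\begin{equation}
\label{P_bounds}
 \frac{cI}{t-s+1}\leq P_s\leq\frac{CI}{t-s+1}\quad(0\leq s\leq t),
 \qquad \|\Gamma_j\|+\|A_j\|\leq\frac C{t-j}.
\end{equation}

\begin{lmm}
\label{l_A}
The sum $H=\sum_{j=0}^{t-1}(t-j)\|A_j\|^2$ satisfies $H\leq C(1+S_t)$.
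\end{lmm}
\textit{Proof.}
Put $B_j=\Gamma_j-P_j$, so that $\|A_j-B_j\|\leq C(t-j)^{-2}$. All indices in
$I_{k_t+1}$ are negative, hence $\bar a_{k_t}=I$ and $B_0=0$. For $j\in I_k$
with $j\geq0$ and $m=t-j\geq2$,
\[
 B_{j+1}-B_j=-\frac{\bar a_k^{-1}(a_j-\bar a_k)\bar a_k^{-1}}{m^2}
 +\frac{\bar a_k^{-1}}{m^2(m-1)}
 +\1{m=2^k}\frac{\bar a_{k-1}^{-1}-\bar a_k^{-1}}{m-1}.
\]
Since $\bar a_{k-1}$ is the average over~$I_k$, we have
$\|\bar a_{k-1}-\bar a_k\|\leq\omega_k$. Summation by parts in the first term
shows that these increments, summed over any subinterval of~$I_k$, have norm at
most $C2^{-k}(\omega_k+2^{-k})$. Therefore
\[
 (t-j)\|A_j\|\leq C\sum_{l=k}^{k_t}2^{k-l}(\omega_l+2^{-l}),
 \qquad j\in I_k,\ j\geq0.
\]
As $\sum_{j\in I_k}(t-j)^{-1}\leq1$, the Cauchy--Schwarz inequality gives
\[
 H\leq C\sum_{k=0}^{k_t}\sum_{l=k}^{k_t}2^{k-l}(\omega_l+2^{-l})^2
 \leq C(1+S_t).
\]
\qed

\noindent
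\textit{Proof of Theorem~\ref{t_key}.}
With $C_0=K^3e^K$, every $\F_j$-measurable vector $\theta$ satisfies
\[
 \ln\IE(e^{\theta\cdot\xi_j}\mid\F_j)
 \leq\tfrac12\theta\cdot a_j\theta+C_0\|\theta\|^3.
\]
This follows from Taylor's formula if $\|\theta\|\leq1$, and from
$\theta\cdot\xi_j\leq K\|\theta\|$ otherwise. Take $\theta_j=\Gamma_j(y-X_j)$
and define
\begin{align*}
 q_s(y)&=-\frac{\|y-X_0\|^2}{2t}
 +\sum_{j=0}^{s-1}\Big(\theta_j\cdot\xi_j-\frac12\theta_j\cdot a_j\theta_j\Big),\\
 Z^t_s(y)&=t^{-d/2}\exp\Big(q_s(y)-C_0\sum_{j=0}^{s-1}\|\theta_j\|^3\Big).
\end{align*}
This is a positive supermartingale with the required initial value.

The function $q_s$ is a quadratic polynomial with Hessian $-P_s$. Write
\begin{equation}
\label{quadratic}
 q_s(y)=\gamma_s+b_s\cdot(y-X_s)-\tfrac12(y-X_s)\cdot P_s(y-X_s),
\end{equation}
so that $\gamma_0=0$ and $b_0=0$. With $z=y-X_j$ we have
$q_{j+1}(y)=\gamma_j+b_j\cdot z+\xi_j\cdot\Gamma_jz-\frac12z\cdot P_{j+1}z$.
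Substituting $z=(y-X_{j+1})+\xi_j$, we find
\begin{equation}
\label{recursion}
 b_{j+1}=b_j+A_j\xi_j,\qquad
 \gamma_{j+1}=\gamma_j+b_j\cdot\xi_j+\tfrac12\xi_j\cdot(\Gamma_j+A_j)\xi_j.
\end{equation}

We first compute the drift of~$\gamma$. The eigenvalues $x_i$ of
$P_j^{-1}\Gamma_ja_j\Gamma_j$ lie in $[0,C/(t-j)]$, and
$0\leq\ln(1+x_i)-\frac{x_i}{1+x_i}\leq x_i^2$. Consequently,
\[
 \ln\det P_{j+1}-\ln\det P_j
 =\tr(\Gamma_jP_{j+1}^{-1}\Gamma_ja_j)+O\big((t-j)^{-2}\big).
\]
Since $\Gamma_j=P_{j+1}+A_j$, we have the identity
\[
 \Gamma_jP_{j+1}^{-1}\Gamma_j=\Gamma_j+A_j+A_jP_{j+1}^{-1}A_j.
\]
So the drift $\frac12\tr((\Gamma_j+A_j)a_j)$ telescopes, up to a summable error
and a term that is \emph{quadratic} in~$A_j$. By \eqref{P_bounds},
\begin{equation}
\label{gamma}
 \Big|\gamma_s-\frac d2\ln\frac t{t-s+1}-M_s-N_s\Big|\leq C(1+H),
\end{equation}
where $M$ and $N$ are the martingales
\[
 M_s=\sum_{j<s}b_j\cdot\xi_j,\qquad
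 N_s=\frac12\sum_{j<s}\tr\big((\Gamma_j+A_j)(\xi_j\xi_j^T-a_j)\big).
\]

Next we control $b$. By \eqref{recursion},
\[
 (t-j)\|b_{j+1}\|^2-(t-j+1)\|b_j\|^2
 =-\|b_j\|^2+(t-j)\big(2b_j\cdot A_j\xi_j+\|A_j\xi_j\|^2\big).
\]
Put $Q_s=\sum_{j<s}\|b_j\|^2$ and $M'_s=2\sum_{j<s}(t-j)b_j\cdot A_j\xi_j$.
Summing over $j<s$ gives
\begin{equation}
\label{energy}
 (t-s+1)\|b_s\|^2+Q_s\leq K^2H+M'_s.
\end{equation}

Let $U_t$ be the sum of the three nonnegative random variables
\begin{gather*}
 \max_{s\leq t}\big(|M_s|\vee|M'_s|-\tfrac12Q_s\big),\qquad
 \max_{s\leq t}|N_s|,\\
 \zeta=\max_{1\leq m\leq t}\Big(\frac{\|X_t-X_{t-m}\|^2}m-m^{1/6}\Big)^+ .
\end{gather*}
Given $\F_0$, each of them exceeds $u$ with probability at most $Ce^{-cu}$.
For the first, note that the increments of $M$ and $M'$ are bounded by
$C_2\|b_j\|$. By Hoeffding's lemma,
$\exp\big(C_2^{-2}(\pm M_s-\frac12Q_s)\big)$ is a supermartingale, and so is
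the same expression with~$M'$; we apply the maximal inequality to these. For
the second, use Azuma's inequality and the bound $C/(t-j)$ on the increments
of~$N$. For the third, Azuma's inequality gives the bound
$\sum_mCe^{-c(u+m^{1/6})}$.

Define $\Xi_t=1+S_t+U_t$. Since $e^{c(S_t+U_t)}\leq e^{2cS_t}+e^{2cU_t}$,
Lemma~\ref{l_jones} implies~\eqref{Xi_mom}. By \eqref{energy} we have
$(t-s+1)\|b_s\|^2+\frac12Q_s\leq K^2H+U_t$, and then $|M_s|\leq K^2H+2U_t$.
Together with Lemma~\ref{l_A} and~\eqref{gamma}, this shows that for all
$s\leq t$
\begin{equation}
\label{coeffs}
 (t-s+1)\|b_s\|^2+\Big|\gamma_s-\frac d2\ln\frac t{t-s+1}\Big|\leq C\Xi_t.
\end{equation}

Now let $m=t-s+1$ and $z=y-X_s$. By \eqref{P_bounds}, if $c_0$ is small enough,
\[
 b_s\cdot z-\tfrac12z\cdot P_sz\leq Cm\|b_s\|^2-c_0\|z\|^2/m,
\]
so \eqref{Z_up} follows from \eqref{quadratic} and~\eqref{coeffs}.

If $\|z\|^2\leq m$, the same formulas give
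$q_s(y)\geq\frac d2\ln(t/m)-C\Xi_t$, and it remains to bound the cubic terms.
For $j<s$ put $i=t-j\geq m$. Then
\[
 \|y-X_j\|\leq\sqrt m+\|X_t-X_s\|+\|X_t-X_j\|
 \leq C\min\Big(i,\sqrt{i(\zeta+i^{1/6})}\Big).
\]
Hence
\[
 \sum_{j<s}\|\theta_j\|^3
 \leq C\sum_{i\geq1}\min\big(1,(\zeta/i)^{3/2}+i^{-5/4}\big)
 \leq C(1+\zeta)\leq C\Xi_t,
\]
which proves~\eqref{Z_low}.
\qed

\section{Proofs of Theorems~\ref{t_upper} and~\ref{t_lower}}
\label{s_gauss}

\textit{Proof of Theorem~\ref{t_upper}.}
Put $W_t=e^{-2C_1\Xi_t}$ and $\alpha=c_1/(2C_1)$. Then \eqref{eq_weight} is the
same as~\eqref{Xi_mom}. By \eqref{Z_low} at time~$t$ and \eqref{Z_up} at
time~$s$,
\[
 W_t\1{\|X_t-y\|\leq1}\leq p_{t-s}(y-X_s)\,\frac{Z^t_t(y)}{Z^t_s(y)}.
\]
Taking the conditional expectation gives~\eqref{eq_upper}.
\qed

We record that, for $\vartheta\in(0,1)$,
\begin{equation}
\label{few_bad}
 \sum_{t=1}^n\IP[W_t<\vartheta\mid\F_0]\leq C\vartheta^\alpha n.
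\end{equation}

The lower bound is obtained from the upper one by the covering method of Krylov
and Safonov~\cite{KS}, in the form with stacked boxes found in~\cite{IS}. We
give the details, because our process is neither Markov nor continuous. The
first step is to steer the process.

\begin{lmm}
\label{l_steer}
There is $\rho_0$ such that for all integers $\rho\geq\rho_0$ and
$n\geq\rho^2$, on the event $\{\|z-X_0\|\leq dn/\rho\}$,
\[
 \IP\big[\|X_n-z\|<\rho/4\mid\F_0\big]\geq e^{-Cn/\rho^2}.
\]
\end{lmm}
\textit{Proof.}
Split $[0,n]$ into $\lfloor n/\rho^2\rfloor$ intervals with lengths in
$[\rho^2,2\rho^2]$, and split the segment from $X_0$ to $z$ into the same
number of equal parts, each of length at most $2d\rho$. This reduces the lemma
to a constant lower bound in the case $\rho^2\leq n\leq2\rho^2$,
$\|z-X_0\|\leq3d\rho$.

In that case put $Y_j=\frac4\rho\big(X_j-X_0-\frac jn(z-X_0)\big)$, and
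consider the $C^3$ function $\psi(x)=w^4$, where $w=(1-\|x\|^2)^+$. We have
$\nabla\psi=-8w^3x$ and $\nabla^2\psi=48w^2xx^T-8w^3I$. The jumps of $Y$ are
$O(\rho^{-1})$ and its drift is $O(\rho^{-2})$. With $w$ evaluated at~$Y_j$,
Taylor's formula gives
\begin{align*}
 \IE\big(\psi(Y_{j+1})-\psi(Y_j)\mid\F_j\big)
 &\geq\rho^{-2}\big(cw^2(1-w)-Cw^3\big)-C\rho^{-3}\\
 &\geq-C'\rho^{-2}\psi(Y_j)-C\rho^{-3}.
\end{align*}
So $\IE(\psi(Y_n)\mid\F_0)\geq(1-C'\rho^{-2})^n-2C/\rho\geq c$ for large
$\rho$. Since $\psi(Y_n)\leq\1{\|X_n-z\|<\rho/4}$, we are done.
\qed

We take $\rho_0$ to be a large power of~$2$. For a power of two
$\rho\geq\rho_0$, a \emph{box of side $\rho$} is a set
\[
 [i\rho^2,(i+1)\rho^2)\times\big(\rho y+[0,\rho)^d\big),
 \qquad i\in\Z,\ y\in\Z^d.
\]
Its \emph{parent} is the box of side $2\rho$ containing it. A \emph{region} is
a finite union of boxes of side~$\rho_0$. For a region~$E$, let $|E|$ be its
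Lebesgue measure and let
\[
 \mu(E)=\sum_{t\geq0}\IP[(t,X_t)\in E].
\]

\begin{lmm}
\label{l_dense}
There is $\eta\in(0,1)$ with the following property. Let $Q$ be a box of
side~$\rho$, with initial time $t_0$ and spatial centre~$z$, and let $E$ be a
region with $|Q\setminus E|\leq\eta|Q|$. If $0\leq s\leq t_0-\rho^2$, then on
the event $\{\|z-X_s\|\leq d(t_0-s)/\rho\}$,
\[
 \sum_{t\geq t_0}\IP[(t,X_t)\in E\cap Q\mid\F_s]
 \geq c\rho^2e^{-C(t_0-s)/\rho^2}.
\]
\end{lmm}
\textit{Proof.}
By Lemma~\ref{l_steer}, it is enough to prove the bound $c\rho^2$ when $t_0=0$
and $\|X_0-z\|<\rho/4$. Let $n=\lfloor\rho^2/(32K^2)\rfloor$. By Chebyshev's
inequality, the expected number of $t\in(n/2,n]$ with $(t,X_t)\in Q$ is at
least~$n/4$. The set $Q\setminus E$ consists of at most $\eta\rho^{d+2}$ unit
cubes. By \eqref{eq_upper} and~\eqref{few_bad}, the expected number of
$t\in(n/2,n]$ with $(t,X_t)\in Q\setminus E$ is at most
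$C\eta\rho^2/\vartheta+C\vartheta^\alpha n$. This is below $n/8$ if we choose
first $\vartheta$ and then $\eta$ small enough.
\qed

\begin{lmm}
\label{l_cover}
For every $\eps>0$ there are $\delta_1,R_0>0$ such that, if $R\geq R_0$ and
$X_0\in[-R,R]^d$, then every region $E\subset[R^2,2R^2)\times[-R,R)^d$ with
$|E|\geq\eps R^{d+2}$ satisfies $\mu(E)\geq\delta_1R^2$.
\end{lmm}
\textit{Proof.}
Given any region $E$, call a box $Q$ \emph{dense} if
$|Q\setminus E|\leq\eta|Q|$. The maximal dense boxes are disjoint and
cover~$E$. Their parents are not dense, and any two boxes are disjoint or
nested, so the union of these parents has measure at least $|E|/(1-\eta)$.

Fix an integer $m$ with $\frac m{m+2}\cdot\frac1{1-\eta}\geq1+\frac\eta2$. To a
maximal dense box of side $\rho$ with parent $[a,a+4\rho^2)\times B$, attach
the \emph{stack}
\[
 [a-4(m+1)\rho^2,\,a-4\rho^2)\times B.
\]
Let $E^*$ be the region formed by all the stacks. We claim that
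\begin{equation}
\label{growth}
 |E^*|\geq(1+\eta/2)|E|,\qquad\mu(E^*)\leq C\mu(E).
\end{equation}
Consider a line parallel to the time axis. If a component of $E^*$ on this line
has length~$l$, then prolonging it forward by $2l/m$ covers the parents of all
stacks that contribute to it. This gives the first inequality. For the second,
apply Lemma~\ref{l_dense} at the first entrance of $(t,X_t)$ into the stack
of~$Q$. If $\pi$ is the probability of entering, then
$\mu(E\cap Q)\geq c\rho^2\pi$, while the stack has $\mu$-measure at most
$4m\rho^2\pi$. Summing over $Q$ proves~\eqref{growth}.

Let $E_0=E$, $E_{j+1}=E_j^*$ and $D=[R^2/2,2R^2)\times[-2R,2R)^d$. Choose
$j_0=j_0(\eps)$ with $(1+\eta/2)^{j_0}\eps R^{d+2}>|D|$. Then choose a power of
two $\kappa\leq1/8$ such that $2j_0\kappa\leq1$ and $8(m+2)j_0\kappa^2\leq1$,
and put $R_0=\rho_0/\kappa$. As long as all dense boxes have side at most
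$\kappa R$, one step of the construction extends the region by at most
$2\kappa R$ in each space coordinate and by at most $4(m+2)\kappa^2R^2$
backward in time. After $j_0$ such steps we would have $E_{j_0}\subset D$, which
contradicts~\eqref{growth}.

Hence, for some $j<j_0$, the region $E_j$ lies in~$D$ and has a dense box of
side greater than~$\kappa R$. By averaging, it has a dense box of side exactly
$\kappa R$, and this box lies in~$D$. Lemma~\ref{l_dense} applies to it with
$s=0$ and gives $\mu(E_j)\geq c\kappa^2e^{-C/\kappa^2}R^2$. The second
inequality in \eqref{growth} finishes the proof.
\qed

\noindent
\textit{Proof of Theorem~\ref{t_lower}.}
Put $r_0=K\rho_0^2+\rho_0\sqrt d$. Let $F$ be the set of pairs for which
\eqref{eq_lower} fails, and suppose that it has more than $\eps R^{d+2}$
elements. Let $E$ be the union of the boxes of side $\rho_0$ that meet~$F$. If
the process visits such a box, then $\|X_t-y\|\leq r_0$ for every integer point
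$(t,y)$ in it. So Lemma~\ref{l_cover} and \eqref{few_bad} give
\[
 \delta_1\rho_0^{-2}R^2\leq\sum_{(t,y)\in F}\IP[\|X_t-y\|\leq r_0]
 \leq2^d\delta R^2/\vartheta+C\vartheta^\alpha R^2.
\]
This is false if first $\vartheta$ and then $\delta$ are chosen small enough.
\qed

For later use, set
\[
 \chi(t,y)=W_t\1{\|X_t-y\|\leq r_0},\qquad
 \ell(y)=\sum_{R^2\leq t<2R^2}\chi(t,y).
\]
Cover balls of radius $r_0$ by unit balls and apply \eqref{eq_upper} twice. For
$R^2\leq s\leq t$ this yields
\begin{equation}
\label{two_point}
 \IE\big(\chi(s,x)\chi(t,y)\big)\leq CR^{-d}\,p_{t-s}\big((x-y)/2\big).
\end{equation}
Summing over $s$ and $t$, we get for $d\geq2$
\begin{equation}
\label{two_green}
 \IE\big(\ell(x)\ell(y)\big)\leq CR^{2-d}G(x-y).
\end{equation}
Also, under the assumptions of Theorem~\ref{t_lower},
\begin{equation}
\label{one_green}
 \IE\ell(y)\geq\tfrac12\delta R^{2-d}
 \quad\text{for all but at most $2\eps R^d$ sites }y\in\Lambda_R.
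\end{equation}

\section{Proof of Theorem~\ref{t_cap}}
\label{s_cap}

The lower bound in \eqref{eq_cap} will follow from the second moment method.
The upper bound needs another argument, since the process may hit $A$ at a time
when its weight is small. For $n=2^N$ let
\[
 G_n(z)=\sum_{k=0}^N2^{k(1-d/2)}\1{\|z\|^2\leq2^k}.
\]
For simple random walk, the Green function with pole at $y$ gives a
supermartingale. The next lemma says that the resulting optional stopping bound
holds for every elliptic martingale on average over~$y$, even though each pole
has its own stopping time.

\begin{lmm}
\label{l_stop}
Let $n=2^N$. For every elliptic martingale and every family of stopping times
$(\sigma_y,y\in\Z^d)$,
\begin{equation}
\label{eq_stop}
 \sum_{y\in\Z^d}\IE\big(G_n(y-X_{\sigma_y})\1{\sigma_y<n}\big)\leq Cn.
\end{equation}
\end{lmm}
\textit{Proof.}
Below, $J$ runs over the dyadic intervals of integers in $[0,n)$. Put
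\[
 f(J)=|J|^{-d/2}\,
 \big|\{y:\sigma_y\in J,\ \|y-X_{\sigma_y}\|^2\leq|J|\}\big|.
\]
The left side of \eqref{eq_stop} equals $\IE\sum_J|J|f(J)$.

We first truncate $f$. Let $\tau$ be the first time in $J$ at which the number
of sites counted so far reaches $|J|^{d/2}$; it exists exactly when
$f(J)\geq1$. Every site counted at time $\tau$ or later is within distance
$|J|^{1/2}+\max_{i\leq|J|}\|X_{\tau+i}-X_\tau\|$ of~$X_\tau$. By Azuma's
inequality, the conditional mean of the number of such sites is at most
$C|J|^{d/2}$. Hence $\IE f(J)\leq C\IE(f(J)\wedge1)$.

So it suffices to bound $\Phi$, the supremum of
$n^{-1}\IE\sum_J|J|(f(J)\wedge1)$ over all elliptic martingales, all families
of stopping times and all $N\leq N_0$, by a constant independent of~$N_0$. Note
that $\Phi\leq N_0+1<\infty$. We use a stopping argument of John--Nirenberg
type.

Let $J^-=J-2|J|$ be $J$ shifted back by twice its length. Put
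$w(J)=f(J^-)\wedge1$ if $J^-\subset[0,n)$, and $w(J)=0$ otherwise. Then $w(J)$
is $\F_{\min J}$-measurable. At most two intervals of each length are not of
the form~$J^-$, so
\begin{equation}
\label{shift}
 \sum_J|J|(f(J)\wedge1)\leq4n+\sum_J|J|w(J).
\end{equation}
Let $D_t=\sum_{J\ni t}w(J)$, so that $D_0=0$. If $t\in J$ and $y$ is counted in
$f(J^-)$, then $|J|\leq t-\sigma_y+1\leq3|J|$. For given $t$ and $y$ this leaves
at most two choices of~$J$, and \eqref{Z_low} applies with $s=\sigma_y$. Thus,
for $t\geq1$,
\[
 D_t\leq Ce^{C_1\Xi_t}\sum_yZ^t_{\sigma_y\wedge t}(y).
\]
By optional stopping, the last sum has mean at most
$\sum_y\IE Z^t_0(y)\leq C$. In view of \eqref{Xi_mom}, there is a constant $v$
such that
\begin{equation}
\label{half}
 \IE\big|\{t<n:D_t>v\}\big|\leq n/2.
\end{equation}

Let $J_1,J_2,\ldots$ be the maximal intervals $J'$ for which
$\sum_{J\supseteq J'}w(J)>v$. They partition the set in~\eqref{half}, and
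whether a given $J'$ is among them is known at time $\min J'$. The intervals
$J$ that are contained in no $J_i$ contribute at most $vn$ to
$\sum_J|J|w(J)$. Those contained in $J_i$ contribute at most
\[
 4|J_i|+\sum_{J\subseteq J_i}|J|(f(J)\wedge1),
\]
where the first term accounts for the intervals with $J^-\not\subset J_i$. By
the definition of $\Phi$, applied to the process restarted at time $\min J_i$,
the conditional mean of the last sum at that time is at most $\Phi|J_i|$. With
\eqref{shift} and \eqref{half} we obtain $\Phi\leq v+8+\Phi/2$, that is,
$\Phi\leq2v+16$.
\qed

\noindent
\textit{Proof of Theorem~\ref{t_cap}.}
Assume $R\geq r_0$, and let $n$ be the power of two in $[9dR^2,18dR^2)$. Then
$G_n(z)\geq cG(z)$ whenever $\|z\|\leq3\sqrt dR$. Define
\[
 Y(x)=\sup_\sigma\IE\big(G_n(x-X_\sigma)\1{\sigma<n}\big),
\]
the supremum being over stopping times. Lemma~\ref{l_stop} gives
$\sum_{x\in\Lambda_R}Y(x)\leq C_3R^2$. Take $\delta$ from
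Theorem~\ref{t_lower} with $\eps/4$ in place of~$\eps$, and let
\[
 \Lambda'=\big\{x\in\Lambda_R:\ \IE\ell(x)\geq\tfrac12\delta R^{2-d},\
 Y(x)\leq2C_3\eps^{-1}R^{2-d}\big\}.
\]
By \eqref{one_green} and Markov's inequality,
$|\Lambda_R\setminus\Lambda'|\leq\eps R^d$.

Let $A\subset\Lambda'$, and let $\nu$ attain the minimum in the definition of
$\capa(A)$. The random variable $\sum_x\nu(x)\ell(x)$ has mean at least
$\frac12\delta R^{2-d}$. By \eqref{two_green}, its second moment is at most
$CR^{2-d}/\capa(A)$. It is therefore positive with probability at least
$c\delta^2R^{2-d}\capa(A)$, which proves the lower bound, even with $2R^2$ in
place of~$3R^2$. If $X$ is irreducible, then from within distance $r_0$ of $A$
it enters $A$ in a bounded number of steps with probability bounded below. So
the lower bound also holds with $0$ in place of~$r_0$.

For the upper bound, note that moving a small part of the mass of $\nu$ to a
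point $y\in A$ cannot decrease the energy. This means that
$\sum_x\nu(x)G(x-y)\geq1/\capa(A)$ for all $y\in A$. Let $\sigma$ be the first
time at which $\dist(X_t,A)\leq r_0$. On $\{\sigma<\infty\}$ we then have
$\sum_x\nu(x)G_n(x-X_\sigma)\geq c/\capa(A)$. Hence
\[
 \frac{c\,\IP[\sigma<3R^2]}{\capa(A)}\leq\sum_x\nu(x)Y(x)
 \leq2C_3\eps^{-1}R^{2-d},
\]
as required.
\qed

\section{Proofs of Theorem~\ref{t_meet} and Corollary~\ref{c_range}}
\label{s_meet}

\textit{Proof of Theorem~\ref{t_meet}.}
Constants may now depend on~$k$. We may assume that the starting points are
deterministic and that each $X^i$ carries its natural filtration, because the
properties in Definition~\ref{d_terms} survive this change. Given all $k$
trajectories up to a fixed time, their continuations are then independent
elliptic martingales.

We begin with a single scale. Suppose that $R$ is large and that all the
processes start in $[-R,R]^d$. Let $\chi_i,\ell_i$ be the variables $\chi,\ell$
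for~$X^i$. In case~(i), put $b=2-(k-1)d\geq0$ and
\[
 N=\sum_{R^2\leq t<2R^2}\ \sum_{y\in\Lambda_R}\ \prod_{i=1}^k\chi_i(t,y).
\]
Theorem~\ref{t_lower} with $\eps=1/(4k)$ and independence give
$\IE N\geq cR^b$. By \eqref{two_point},
\[
 \IE N^2\leq CR^{b}\sum_{m=0}^{R^2}(m+1)^{-(k-1)d/2}\leq CR^{2b}\ln R.
\]
In case~(ii), put $b=d-k(d-2)\geq0$ and
\[
 N=\sum_{y\in\Lambda_R\setminus\Lambda_{R/2}}\ \prod_{i=1}^k\ell_i(y).
\]
Now \eqref{one_green} with the same $\eps$ gives $\IE N\geq cR^b$, and
\eqref{two_green} gives
\[
 \IE N^2\leq CR^b\sum_{z\in\Lambda_{2R}}G(z)^k\leq CR^{2b}\ln R.
\]
In both cases,
\begin{equation}
\label{one_scale}
 \IP[N>0]\geq c/\ln R.
\end{equation}

To combine the scales, let $M\geq4$ be a power of two, $R_j=M^j$ and
$T_j=R_j^2/M$. Then $T_j+2R_j^2\leq T_{j+1}$. Let $B_j$ be the event that
$X^i_{T_j}\in[-R_j,R_j]^d$ for all~$i$. In case~(i), let $E_j$ be the event
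that a meeting of the required kind occurs during $[T_j,T_{j+1})$. In
case~(ii), let it be the event that during this period all the processes come
within distance $r_0$ of one site outside~$\Lambda_{R_j/2}$.

By \eqref{one_scale}, for large $j$ the conditional probability of $E_j$ given
the past at time $T_j$ is at least $c\mathbf 1_{B_j}/(j\ln M)$. L\'evy's
conditional Borel--Cantelli lemma shows that infinitely many $E_j$ occur a.s.\
on the event $\{\sum_j\mathbf 1_{B_j}/j=\infty\}$. Off this event, the averages
of $\mathbf 1_{B_j^c}$ with weights $1/j$ tend to~$1$. By Fatou's lemma and
Chebyshev's inequality, the probability of that is at most
\[
 \limsup_j\IP[B_j^c]\leq4kK^2/M.
\]
Letting $M\to\infty$ proves (i) and~(ii).

It remains to treat irreducible martingales. In~(i), under the extra
assumption, each approximate meeting is followed by an exact one within a
bounded time, with conditional probability bounded below. So L\'evy's lemma
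applies again. In~(ii), suppose we already know that infinitely many sites are
visited by $X^1,\ldots,X^{i-1}$ and approached within distance $r_0$ by the
other processes. Condition on all the processes except~$X^i$, and let $A$ be
the set of sites with the required property for them. Then $X^i$ approaches
infinitely many sites of the now deterministic set~$A$. On first approaching
such a site, it visits that site within a bounded time with conditional
probability bounded below. Hence it visits infinitely many sites of~$A$, and we
conclude by induction on~$i$.
\qed

\noindent
\textit{Proof of Corollary~\ref{c_range}.}
By the Cauchy--Schwarz inequality,
\[
 \Big(\sum_{t=1}^mW_t\Big)^2\leq|\RR_m|\sum_{s,t=1}^mW_sW_t\1{X_s=X_t}.
\]
For $s\leq t$, apply \eqref{eq_upper} with a rational point $y$ within
distance~$1$ of~$X_s$, chosen $\F_s$-measurably. This shows that the double sum
has mean at most $2m\varphi_m$, so it is at most $8m\varphi_m$ with probability
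at least~$3/4$. By \eqref{eq_weight} and the inequalities of Markov and Jensen,
$\sum_{t\leq m}W_t\geq cm$ with probability at least~$3/4$. Therefore
$\IP[|\RR_m|\geq cm/\varphi_m\mid\F_0]\geq1/2$. Applying this on
$\lfloor n/m\rfloor$ consecutive time intervals gives the first claim, and the
case $m=n$ gives the lower bound on $\IE|\RR_n|$.

The upper bound is trivial for $d\geq3$. For $d=2$, use Lemma~\ref{l_stop} with
$\sigma_y$ the hitting time of~$y$, and note that $G_{2^N}(0)=N+1$.
\qed

\section{Final remarks and open problems}
\label{s_final}

The moment bound \eqref{eq_weight} cannot hold for all~$\alpha$, however the
weight is chosen. Indeed, \eqref{eq_upper}, \eqref{eq_weight} and H\"older's
inequality give
\[
 \sum_{t=1}^n\IP[X_t=0]\leq C\varphi_n^{\alpha/(1+\alpha)}n^{1/(1+\alpha)}.
\]
For the planar walks of Example~\ref{ex_radial} that make $n^p$ visits to the
origin, this forces $\alpha\leq\frac1p-1$. So the polynomial relation between
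the proportion of discarded times and the constant in the Gaussian bound is of
the right form. We do not know the best value of $\alpha$ for given ellipticity
constants, nor how it is related to the exponent of~\cite{AZ}.

The exceptional sites in Theorems~\ref{t_lower} and~\ref{t_cap} depend on the
law of the martingale, as they must, since Example~\ref{ex_radial} can be
centred anywhere. Theorem~\ref{t_meet} is unaffected by them because $k$ sets of
small density cannot cover a box.

Finally, we have treated only martingales. The paper~\cite{MP} also asks about
strongly directed submartingales, a class that contains the excited random
walk, and our results do not address that part of the question. For such a
process one would have to forecast the drift along with the covariance. It
would be interesting to know what replaces Theorem~\ref{t_key} there.

\end{document}
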